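\documentclass[onecolumn,amsmath,amssymb]{revtex4}
\begin{document}

\title{Highly damped quasinormal modes of Schwarzschild black holes to all orders and for all multipoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the highly damped quasinormal modes of the $D$-dimensional Schwarzschild black hole without keeping the multipole number $l$ fixed. For $D\ge4$ we prove an expansion of the quantization condition to all orders in $n^{-(D-3)/(D-2)}$, where $n$ is the overtone number. It is uniform for $l^2\lesssim n^{(D-3)/(D-2)}$, and a second formula covers larger $l$, up to a small multiple of $n$. Electromagnetic modes in five dimensions, whose fate was open, are shown to leave the physical sheet, with a real part that decreases logarithmically. For $D=4,5$ we also treat $l$ comparable with $n$, and prove a Weyl law with an explicit constant for the modes in the whole lower half-plane. Such a law had been proved only in a small sector next to the real axis.
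\end{abstract}

\maketitle

\section{Introduction}

The ringing of a Schwarzschild black hole is described by its quasinormal (QN) frequencies, labeled by a multipole number $l$ and an overtone number $n$. Nollert \cite{nollert} found that their real part tends to a constant as $n\to\infty$, and Hod \cite{hod} recognized the constant as $T\ln3$, with $T$ the Hawking temperature. Motl and Neitzke \cite{motl} derived it from the condition $e^{\omega/T}=-(1+2\cos\pi j)$, where $j$ depends on the field. The first correction in four dimensions was obtained in \cite{first}. Cardoso, Lemos and Yoshida \cite{CLY} showed that in $D$ dimensions it scales as $n^{-(D-3)/(D-2)}$, and confirmed this numerically for $D=4,5$.

Later work went further at fixed $l$. Shu and Shen \cite{shu} treated the first order for general $D$. In four dimensions, Kao \cite{kao} computed the second order, and Casals and Ottewill \cite{casals} the electromagnetic $n^{-3/2}$ term. The problem has been revisited with exact WKB methods \cite{miyachi}, and the fractional powers have been related to the geometry near the singularity \cite{kasner}. For Kerr black holes Hatsuda \cite{hatsuda} has given a formal expansion to all orders, and has described the crossover to zero rotation.

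Two questions remain. The first, raised in \cite{motl,CLY}, concerns electromagnetic fields in five dimensions, where $1+2\cos\pi j=0$. The computed real parts fall towards zero, but it was not decided whether the modes then disappear (see also \cite{review}). The second concerns the dependence on $l$. The corrections grow like powers of $l^2$, so the formulas above miss almost all the modes below a given large frequency. Jaramillo {\it et al.} \cite{jaramillo} conjectured that the number of these modes obeys a Weyl law. Hitrik and Zworski \cite{HZ} described the four-dimensional scalar modes of large $l$ in a small sector below the real axis, and Stucker \cite{stucker} proved the Weyl law in such a sector.

We answer the first question, and we answer the second for $D=4,5$. For every $D$ we also extend the result of \cite{CLY} to all orders and to growing $l$. The method is an exact form of the monodromy argument of \cite{motl}, written with a cross-ratio of recessive solutions, as is customary in exact WKB analysis \cite{voros}. Section \ref{four} states the four-dimensional results, and Sec.~\ref{general} contains the general statements and all the proofs.

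\section{QN frequencies of the four-dimensional Schwarzschild black hole}
\label{four}

We set the horizon radius to one and take the time dependence $e^{-i\omega t}$. Our frequencies are therefore the complex conjugates of those in \cite{CLY}. In four dimensions $T=1/4\pi$, and we put $L=l+1/2$. For scalar, electromagnetic and Regge--Wheeler perturbations there are three regimes.

For $l\lesssim n^{1/4}$,
\begin{equation}
e^{\omega/T}=1-{\cal C}(E)\,{\cal C}(iE)+O(n^{-1/2}),\qquad E=\frac{2l(l+1)}{\sqrt n},
\end{equation}
where ${\cal C}$ is a Stokes multiplier of the sextic oscillator. The value $\ln3$ belongs to $E=0$. For $n^{1/4}\ll l\ll n$ the real part is large and, to leading order, independent of the spin:
\begin{equation}
\frac{{\rm Re}\,\omega}{T}\sim\frac{B(1/6,3/2)}{\sqrt3}\left(\frac{2L^4}{n}\right)^{1/3},
\end{equation}
with $B$ the beta function. For $n/L$ in a compact subset of $(0,\infty)$,
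\begin{equation}
\omega=L\,w\!\left(\frac{n+1/2}{L}\right)+O(L^{-1}),
\label{BS}
\end{equation}
where $w(\nu)$ is the unique solution in the fourth quadrant of
\begin{equation}
\nu=iw\int_{2/\sqrt{27}}^{w}{}_2F_1\!\left(\frac16,\frac56;1;1-\frac{27v^2}{4}\right)\frac{dv}{v^2}.
\end{equation}
Bohr--Sommerfeld rules of this kind have long been used as approximations \cite{froman}, and the hypergeometric form of the periods is known \cite{HK}. What we prove is that (\ref{BS}) holds at any ratio $n/L$, and that there are no further modes up to and including the imaginary axis. Counting each mode $2l+1$ times, we find that the number of QN frequencies with $1\le|\omega|\le\Omega$ is
\begin{equation}
N(\Omega)\sim\frac43\,\Omega^3\int_0^\infty\frac{d\nu}{|w(\nu)|^3},\qquad\Omega\to\infty .
\end{equation}

\section{QN frequencies of $D$-dimensional Schwarzschild black holes}
\label{general}

\subsection{Equations and conventions}
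\label{conv}

We write
\begin{equation}
p=D-3,\quad d=D-2,\quad \gamma=\frac pd,\quad \alpha=\frac{p}{d+1},\quad
\lambda=l(l+p),\quad L=l+\frac p2,\quad T=\frac p{4\pi}.
\end{equation}
With $f=1-r^{-p}$, $dx=dr/f$ and $s=i\omega$, the wave equation is \cite{master,CLY}
\begin{equation}
\frac{d^2\Psi}{dx^2}=(s^2+V)\Psi,\qquad
V=f\left[\frac{L^2-1/4}{r^2}+\frac{(1-j^2)d^2}{4r^{d+1}}\right].
\label{wave}
\end{equation}
Here $j=0$ for scalar and gravitational tensor perturbations, and $j=2$ for gravitational vector ones. The electromagnetic vector and scalar types have $j=2/d$ and $j=2-2/d$.

The spectrum is symmetric under $\omega\to-\bar\omega$, so we consider $\varphi=\arg s\in[0,\pi/2]$. Continuing to $\varphi<0$ leads through the cut on the negative imaginary $\omega$ axis, onto the unphysical sheet. Let $\Psi_H\sim e^{-sx}$ be the ingoing Frobenius solution at the horizon. Let $\Psi_\infty\sim e^{sx}$ be the solution that decays along $\arg r=\pi-\varphi$, continued at large $|r|$ to the real axis. We denote Wronskians by $\langle\,,\rangle$ and put $F(s)=\langle\Psi_H,\Psi_\infty\rangle/2s$. The QN frequencies are the zeros of $F(s)/\Gamma(1-2s/p)$; the gamma function removes the poles of the Frobenius series. Below, $c$ and $\delta$ are small positive constants, independent of $l$ and $\omega$.

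Our estimates rest on the Liouville--Green theorem (\cite{olver}, Ch.~6, Theorem 11.1). For an equation $\Phi''=(Q+U)\Phi$ in a variable $z$, call a path {\it progressive} if $Q\ne0$ and $|\arg(\sqrt Q\,dz)|\le\pi/2-c$ on it. This property survives small relative changes of $Q$. Along such a path there is a solution
\begin{equation}
\Phi=Q^{-1/4}e^{\int\sqrt Q\,dz}(1+h),\qquad
|h|,\ |Q^{-1/2}h'|\le e^{\cal V}-1,\qquad
{\cal V}=\int\left|Q^{-1/4}(Q^{-1/4})''-UQ^{-1/2}\right||dz| .
\label{LG}
\end{equation}
If the phase integral diverges at the initial end, this is the solution recessive there. So if a progressive path with small ${\cal V}$ joins two ends, the Wronskian of the two recessive solutions has its nonzero WKB value, up to a factor $1+O({\cal V})$.

We also need the domain of $r(x)$. Choose the real constant in $x$ so that $r=0$ corresponds to $x=\pm i\pi/p$. Following the boundary shows that $x$ maps the sector $0<\arg r<\pi/p$ conformally onto the region between the real axis and two half-lines from $i\pi/p$, with directions $\pi$ and $\pi/p$. Reflection extends $r(x)$ periodically to ${\rm Re}\,x<0$. For $p\ge2$, reflection in the rays $\arg r=k\pi/p$ also extends it from the right half-plane to the exterior of the regular $p$-gon with side $[-i\pi/p,i\pi/p]$. For every $p$, then, $r(x)$ is holomorphic and nonzero in the plane cut along the imaginary axis for $|{\rm Im}\,x|\ge\pi/p$. It also continues from the right to the wedge $0\le\arg(x-i\pi/p)\le\pi/2+\pi/2d$.

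For $\delta\le\varphi\le3\pi/4$, the line through $x=0$ with direction $\pi/2-\delta/2$ is progressive for $Q=s^2$. The solutions $\Psi_H$ and $\Psi_\infty$ are recessive at its two ends. Hence
\begin{equation}
\ln|F(s)|\le O(L^2/|s|),
\label{crude}
\end{equation}
and the same holds at $\bar s$. If $L/|s|$ is small, the line is also progressive for $Q=s^2+L^2f/r^2$, now with ${\cal V}=O(1/|s|)$, so that $F\ne0$. Therefore {\it all QN frequencies with $|\omega|/L$ large enough satisfy $\varphi<\delta$.}

\subsection{An exact quantization condition}

Let $\chi\sim e^{sx}$ at the horizon and $\eta\sim e^{-sx}$ at infinity. Both are recessive for ${\rm Re}\,s>0$. Continue $\chi,\eta,\Psi_\infty$ to the interval $0<r<1$, passing above $r=1$, and call the results $\Psi_0,\Psi_1,\Psi_2$. Let $\Psi_{-1}$ be $\eta$ continued below $r=1$. With $\langle k,k'\rangle=\langle\Psi_k,\Psi_{k'}\rangle$, define
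\begin{equation}
X=\frac{\langle-1,1\rangle\langle0,2\rangle}{\langle-1,0\rangle\langle1,2\rangle}
=1+\frac{\langle-1,2\rangle\langle0,1\rangle}{\langle-1,0\rangle\langle1,2\rangle}.
\label{X}
\end{equation}
The second form is the Pl\"ucker identity. The cross-ratio $X$ does not depend on how the solutions are normalized.

The counterclockwise monodromy around $r=1$ preserves Wronskians. It sends $\Psi_{-1}$ to $\Psi_1$, and $\Psi_0$ to $\xi\Psi_0$, where $\xi=e^{2\pi is/p}$ and $\xi^{-2}=e^{\omega/T}$. Thus $\langle-1,0\rangle=-\xi\langle0,1\rangle$. Also, $v=\Psi_1-\xi\Psi_{-1}$ is the other eigenvector, and so is proportional to $\Psi_H$. From (\ref{X}),
\[
\langle v,\Psi_2\rangle=[1+\xi^2(X-1)]\langle1,2\rangle,\qquad
\langle v,\Psi_0\rangle=(\xi^2-1)\langle0,1\rangle .
\]
Since $\langle\Psi_H,\chi\rangle=\langle1,2\rangle=2s$ and $\langle0,1\rangle=-2sF(-s)$, we get
\begin{equation}
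F(s)F(-s)=-\frac{\langle v,\Psi_2\rangle\langle0,1\rangle}{\langle v,\Psi_0\rangle\langle1,2\rangle}
=1+\frac{X}{e^{\omega/T}-1}.
\label{grey}
\end{equation}
This is an exact counterpart of Neitzke's asymptotic greybody factor \cite{neitzke}. For ${\rm Re}\,s>0$ the zeros of $e^{\omega/T}-1$ are exactly the poles of $\Gamma(1-2s/p)$. In each regime where we use $X$, we shall find $\langle-1,0\rangle\ne0$. The QN frequencies are then, with multiplicity, the roots of
\begin{equation}
e^{\omega/T}=1-X .
\label{exact}
\end{equation}

For $|\varphi|\le\delta$, the computation of $X$ can be moved close to $r=0$. Consider four half-lines in $x$: the image of $0<r<1$, the two horizontal ones from $\pm i\pi/p$ to $+\infty$, and the upper edge of the wedge of Sec.~\ref{conv}. Each is progressive for $Q=s^2$, and $\Psi_0,\Psi_{\pm1},\Psi_2$ are recessive at their far ends. The half-line of $\Psi_k$ reaches $r=0$ inside the sector $|\arg r-k\pi/d|<\pi/2d$, which we call sector $k$. There $x-x(0)\simeq-r^d/d$. At a fixed small $|r|$ we can therefore bend the path onto any ray near the middle of the sector, keeping it progressive.

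\subsection{Perturbative calculation to all orders}

Put $\Psi=r^{d/2}u$ and
\begin{equation}
\epsilon=(d/s)^{\gamma},\qquad E=\lambda\epsilon,\qquad t=(s/d)^{1/d}r .
\end{equation}
With $\theta=t\,d/dt$, Eq.~(\ref{wave}) becomes exactly
\begin{equation}
\theta(g\,\theta u)=\left[\frac{d^2t^{2d}}{g}+\frac{d^2j^2}{4}-Et^p\right]u,\qquad g=1-\epsilon t^p .
\label{scaled}
\end{equation}
{\it There are entire functions $X_m$, depending only on $D$ and $j$, such that for every $N$ and $E_0$,}
\begin{equation}
X=\sum_{m<N}X_m(E)\,\epsilon^m+O(\epsilon^N),
\label{allorders}
\end{equation}
{\it uniformly for $|\varphi|\le\delta$ and $|E|\le E_0$, as $|\omega|\to\infty$.}

To prove this, regard $E$ and $\epsilon$ as independent complex variables. For large $R$ and $|\epsilon|\le cR^{-p}$, let $u_k^R$ be a solution vanishing at $t=Re^{ik\pi/d}$. Let $X^R$ be the cross-ratio (\ref{X}) of these four solutions.

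Fix a large $R_0$. The part $R_0\le|t|\le R$ of the ray $\arg t=k\pi/d$ is progressive, with phase $d\int t^{d-1}dt/g$ and
\[
{\cal V}=O\!\left(\int_{R_0}^\infty t^{p-d-1}dt\right)=O(1/R_0).
\]
For physical $E$ and $\epsilon$, the rest of the path of $\Psi_k$ adds $O(L^2/|s|)=o(1)$. Let $u_{\rm dec}$ and $u_{\rm gr}$ be solutions of the form (\ref{LG}) that decay and grow outwards. In the physical case we may take $u_{\rm dec}=r^{-d/2}\Psi_k$. We have $u_k^R\propto u_{\rm dec}+b\,u_{\rm gr}$, and the two terms have equal modulus at $|t|=R$. At $|t|=R_0$, the logarithmic derivatives of $u_k^R$ and $u_{\rm dec}$ therefore differ by $O(e^{-cR^d})$.

The four logarithmic derivatives determine the cross-ratio, by integration of (\ref{scaled}) along the fixed arc $|t|=R_0$. As $R\to\infty$ they tend uniformly to those of the recessive solutions at $\epsilon=0$; to see this, compare both with $u_k^{R_1}$ for a fixed large $R_1$. Recessive solutions in adjacent sectors are independent, so the denominators in (\ref{X}) stay away from zero. It follows that $X^R$ is holomorphic and uniformly bounded, and that
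\begin{equation}
X^R-X^{R'}=O(e^{-cR^d})\quad(R'\ge R),\qquad X-X^R=O(e^{-cR^d}),
\label{trunc}
\end{equation}
wherever the terms are defined.

By Cauchy's inequality, the coefficients of $\epsilon^m$ in $X^R$ and $X^{R'}$ differ by $O(R^{pm}e^{-cR^d})$ for $R\le R'\le2R$. They thus converge, faster than any power of $R$, to an entire function $X_m(E)$. Taking $R=|\epsilon|^{-1/2p}$ in (\ref{trunc}) gives (\ref{allorders}) with remainder $O(|\epsilon|^{N/2})$. Since $N$ is arbitrary, (\ref{allorders}) follows.

We next identify $X_0$. At $\epsilon=0$, with $z=t^d$ and $\mu=j/2$,
\begin{equation}
(z\partial_z)^2u=\left[z^2+\mu^2-Ez^\gamma/d^2\right]u .
\label{model}
\end{equation}
In the variable $\rho\propto t^{p/2}$ this is the radial oscillator with potential $\rho^{2/\alpha}$, which is sextic for $D=4$ and quartic for $D=5$. Its Stokes data are well studied, and the functional relations that follow are taken from \cite{odeim}. Let $u_0\sim z^{-1/2}e^{-z}$, $q=e^{i\pi\gamma}$ and $u_k(z;E)=u_0(e^{-ik\pi}z;q^kE)$. All Wronskians $\langle u_k,u_{k+1}\rangle$ are equal. Hence $u_{k-1}+u_{k+1}={\cal C}(q^kE)u_k$ for an entire function ${\cal C}$, and
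\begin{equation}
X_0(E)={\cal C}(E)\,{\cal C}(qE).
\label{X0}
\end{equation}
By (\ref{allorders}), $dX/d\omega=O(1/\omega)$. Rouch\'e's theorem then gives one root of (\ref{exact}) for each $n$, wherever $X_0-1$ is bounded away from zero:
\begin{equation}
\frac\omega T=-(2n+1)\pi i+\ln\left[{\cal C}(E)\,{\cal C}(qE)-1\right]+O(n^{-\gamma}),\qquad
E=\lambda\left(\frac{2d}{pn}\right)^\gamma .
\label{cross}
\end{equation}
This sums the highest power of $l$ at every order of perturbation theory. At fixed $l$, and if $X_0(0)\neq1$, iteration of (\ref{exact}) and (\ref{allorders}) gives a complete expansion of $\omega$ in $n^{-\gamma}$ and $n^{-1}$.

Let us extract its first term. For $\mu>0$, let $J(E)$ be the Wronskian of $u_0$ with the solution behaving as $z^\mu$ at the origin. Then
\[
{\cal C}(E)J(E)=e^{i\pi\mu}J(qE)+e^{-i\pi\mu}J(E/q),\qquad
\frac{J'(0)}{J(0)}=-\frac1{d^2}\int_0^\infty z^{\gamma-1}K_\mu I_\mu\,dz
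=-\frac{\Gamma(\frac\gamma2)\Gamma(\frac{1-\gamma}2)\Gamma(\mu+\frac\gamma2)}{4\sqrt\pi\,d^2\,\Gamma(1+\mu-\frac\gamma2)} .
\]
Hence, also at $j=0$ by continuity,
\begin{equation}
{\cal C}(0)=2\cos\frac{\pi j}2,\qquad
{\cal C}'(0)=\frac{\pi^{3/2}\,\Gamma(\frac1{2d})}{d^2\,\Gamma(1-\frac\gamma2)\Gamma(1-\frac\gamma2+\frac j2)\Gamma(1-\frac\gamma2-\frac j2)} .
\end{equation}
To include the first order in $\epsilon$, set $z=d\int_0^t t^{d-1}dt/g$ and $u=(z/t^d)^{1/2}\hat u$. At fixed $l$, Eq.~(\ref{scaled}) turns into (\ref{model}) for $\hat u$, with $E$ replaced by $\lambda_*\epsilon$, where
\begin{equation}
\lambda_*=\lambda+\frac{d\,(2p^2-j^2d)}{4(2d-1)} .
\end{equation}
The omitted terms are $O(\epsilon^2t^{2p})$. They change $X$ by $o(\epsilon)$, as one sees by taking $R=|\epsilon|^{-1/4p}$ in (\ref{trunc}). For $1+2\cos\pi j\ne0$ we obtain
\begin{equation}
\frac\omega T=\ln(1+2\cos\pi j)-(2n+1)\pi i
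+\frac{2(1+q)\cos(\pi j/2)}{1+2\cos\pi j}\,{\cal C}'(0)\,\lambda_*\left(\frac{2d}{pn}\right)^\gamma+O(n^{-2\gamma}).
\label{firstorder}
\end{equation}
This order is known \cite{first,CLY,shu}, and serves as a check. For $j=l=0$ the coefficient of $n^{-\gamma}$ is $1.219(1+i)$ in four dimensions and $1.154+1.999i$ in five. These are the conjugates of the values tabulated in \cite{CLY}.

\subsection{Electromagnetic perturbations in five dimensions}

For $D=5$, write $j=2m/3$, with $m=1$ for the vector type and $m=2$ for the scalar type. Then $X_0(0)=1$, and for $m=2$ the first-order term vanishes too. We can nevertheless find the leading term of $X-1$, because (\ref{scaled}) is now even in $t$. It reads
\[
(\theta^2-m^2)u=\epsilon t^2[\theta(\theta+2)-\lambda]u+O(t^6)u .
\]
The Frobenius recursion gives solutions $u_+=t^m(1+\dots)$ and $u_-=t^{-m}(1+\dots)+\beta_m\epsilon^mu_+\ln t$. The dots are even power series, and
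\[
\beta_1=-(\lambda+1)/2,\qquad\beta_2=-\lambda^2/16 .
\]
By the symmetry we may take $u_2^R(t)=u_{-1}^R(e^{-i\pi}t)$. If $u_{-1}^R=a_-u_-+a_+u_+$, the Wronskian $g(u\,\theta v-v\,\theta u)$ of these two solutions is exactly
\[
\langle-1,2\rangle=(-1)^{m+1}\,2\pi i\,m\,\beta_m\epsilon^ma_-^2 .
\]
The other factors in (\ref{X}) are needed only at leading order. There $u_k=K_{m/3}(e^{-ik\pi}t^3)$, so $\langle k,k+1\rangle=3\pi i$ and $a_-=2^{m/3-1}\Gamma(m/3)e^{-i\pi m/3}$. At fixed $l\ge1$ this yields
\begin{equation}
X-1=b_me^{i\pi m/3}\epsilon^m[1+O(\epsilon)],\qquad
b_1=\frac{(l+1)^2\,\Gamma(1/3)^2}{3\cdot2^{4/3}},\qquad
b_2=\frac{l^2(l+2)^2\,\Gamma(2/3)^2}{3\cdot2^{8/3}} .
\end{equation}
For $m=1$ the duplication formula gives $b_1={\cal C}'(0)\lambda_*$, in agreement with the previous subsection.

For $\varphi\ge0$ we have $|e^{\omega/T}|\ge1$, so (\ref{exact}) has no large roots there. Together with Sec.~\ref{conv}, this proves that {\it for each $l$, the electromagnetic QN frequencies of the five-dimensional black hole form a bounded set on the physical sheet}, as Motl and Neitzke suggested \cite{motl}. The high overtones lie behind the cut, at
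\begin{equation}
\frac\omega T=-\frac{2m}3\ln\frac n3+\ln b_m-\left(2n+1-\frac m3\right)\pi i+O(n^{-2/3}).
\label{em5}
\end{equation}
A logarithm of similar origin occurs in anti-de Sitter space \cite{ness}. For $l=m=1$, the real part of the explicit terms in (\ref{em5}) changes sign near $n=22$. This is only an estimate, but it is comparable with the 30 modes that could be followed in \cite{CLY}.

Five dimensions are the only exception. For $D\ge7$ the electromagnetic limit $\ln(1+2\cos\pi j)$ is positive. For $D=6$ it is zero, but the correction in (\ref{firstorder}) has positive real part for both $j=1/2$ and $j=3/2$. For $D=4$ the real part is a positive multiple of $n^{-3/2}$ at leading order \cite{casals}.

\subsection{Large multipole numbers}
\label{large}

We now let $E$ be large, in any dimension. Put $H=L^{1+\alpha}s^{-\alpha}$, so that $|H|$ is of order $|E|^{d/(d+1)}$. {\it For $|\varphi|\le\delta$, $L\le\delta|\omega|$ and $|H|$ large,}
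\begin{equation}
X=e^{LA(\omega/L)}\left[1+O(1/H)\right],\qquad
A(w)=c_D\,w^{-\alpha}\left[1+O(w^{-2\alpha})\right],\qquad
c_D=\frac{4\sin(\pi\alpha/2)}{D-1}\,B\!\left(\frac\alpha2,\frac32\right),
\label{largeE}
\end{equation}
{\it where $LA$ is the action (\ref{action}) below.}

Take $Q=s^2+L^2f/r^2$ and $r=(L/s)^{2/(d+1)}\tau$. Then
\[
Q\,dx^2=H^2\left(\frac{\tau^{2d}}{g^2}-\frac{\tau^p}g\right)\frac{d\tau^2}{\tau^2},\qquad g=1-(L/s)^{2\alpha}\tau^p .
\]
For large $|\tau|$ we have $Q\simeq s^2$. The four outer paths remain progressive there, and adjacent sectors are joined by straight lines in $\tau^d$.

It remains to join sector $-1$ to sector $1$, and sector $0$ to sector $2$. By stability it suffices to do so for $g=1$ and $\varphi=0$. With $Y=-(2i/p)\tau^{p/2}$ we then have $Q\,dx^2=H^2(1-\tau^{d+1})dY^2$. For the principal root, the argument of $\sqrt{1-\tau^{d+1}}\,dY$ behaves as follows.
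\begin{itemize}
\item Going out along $\arg\tau=\pi/d$, it runs from $-\pi/2d$ to $0$. Coming in along $\arg\tau=-\pi/d$, it runs from $0$ to $\pi/2d$.
\item Going out along $\arg\tau=2\pi/d$, it runs from $\pi/2-\pi/d$ to $0$.
\item Going up the half-line ${\rm Re}\,Y=a'$, ${\rm Im}\,Y\le-a$, with $0<a'\ll a\ll1$, it lies in $(0,\pi/2)$, because ${\rm Im}\,\tau^{d+1}>0$ there. It tends to $0$ at the far end, which is in sector $0$.
\end{itemize}
At $|Y|\simeq a$, where the root is close to $1$, we join these pieces by segments along which ${\rm Re}\,Y$ increases. This gives progressive paths from sector $k-1$ to sector $k+1$, for $k=0,1$. The only singular or turning point between such a path and the outer route through sector $k$ is the simple turning point $\tau_k\simeq e^{2\pi ik/(d+1)}$. By scaling, ${\cal V}=O(1/H)$ on all the paths.

In the outer region let $S=\int\sqrt Q\,dx\simeq H\tau^d/d$, and normalize $\Psi_k\simeq i^kQ^{-1/4}\exp[(-1)^{k+1}S]$. All $\langle k,k+1\rangle$ are then equal to leading order. Taking the inner path from sector $k+1$ to sector $k-1$, in place of the outer one, adds a counterclockwise turn around $\tau_k$. This multiplies $Q^{-1/4}$ by $-i$ and changes $S$ into $2S(\tau_k)-S$. Hence
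\[
\langle k-1,k+1\rangle=\langle k-1,k\rangle\,e^{2(-1)^kS(\tau_k)}\left[1+O(1/H)\right],
\]
which proves the first part of (\ref{largeE}) with
\begin{equation}
LA=2\left[S(\tau_0)-S(\tau_1)\right].
\label{action}
\end{equation}
For $g=1$ the branch in the sector between $\tau_0$ and $\tau_1$ is $dS=iH\tau^{p/2-1}\sqrt{1-\tau^{d+1}}\,d\tau$. Integrating along the two radii gives $LA=2iH(1-e^{i\pi\alpha})B(\alpha/2,3/2)/(d+1)$, which is the second part.

Now $X$ is exponentially large in $|H|$, and $A'$ is small. So (\ref{exact}) has one root for each $n$, given by
\begin{equation}
\frac\omega T=-(2n+1)\pi i+LA(\omega/L)+O(1/H).
\label{largemodes}
\end{equation}
In particular, for $n^{\gamma/2}\ll l\ll n$,
\begin{equation}
\frac{{\rm Re}\,\omega}T\sim c_D\cos\frac{\pi\alpha}2\;L^{1+\alpha}\,(2\pi Tn)^{-\alpha}.
\end{equation}
Since $E_0$ was arbitrary, (\ref{allorders}) and (\ref{largeE}) together cover all modes with $|\omega|/L$ large.

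\subsection{The whole spectrum in four and five dimensions}

For the remaining values of $w=\omega/L$, we set $r^p=\cosh^2(y/2)$ and $\Phi=\sqrt{\sinh y}\;u$. Then
\begin{equation}
\Phi''=\left[\frac{L^2+s^2G}{p^2}+U\right]\Phi,\qquad
G=\frac{\cosh^{2+4/p}(y/2)}{\sinh^2(y/2)},\qquad
U=-\frac1{4\sinh^2y}-\frac{j^2d^2}{4p^2\cosh^2(y/2)} .
\end{equation}
We take $Q=L^2\hat Q/p^2$, with $\hat Q=1+(s/L)^2G$. The horizon is at $y=0$, and the interval $0<r<1$ is the segment from $0$ to $i\pi$. The half-strip $\Sigma=\{{\rm Re}\,y>0,\ 0<{\rm Im}\,y<\pi\}$ is the sector $0<\arg r<\pi/p$. Its mirror image under $y\to-\bar y$ is the conjugate sector.

\bigskip
\centerline{\it (i) Low frequencies}
\medskip

{\it For large $l$ there is no QN frequency with $0<|\omega|\le\delta L$.} This holds for every $D$. In four dimensions it extends Stucker's exclusion result \cite{stucker} from a small sector to the whole quadrant.

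Let $y_*=y_0+ip(\pi-\varphi)$, with $y_0$ fixed and large. On the horizontal half-line from $+\infty$ to $y_*$, the argument of $s^2G$ is close to $0$ modulo $2\pi$, and $\Psi_\infty$ is recessive at the far end. Continue along straight segments to $i\pi/2$ and then to $-y_*$. On these segments $\hat Q=1+O(\delta^2)$, so the whole path is progressive.

We have ${\cal V}=O(1/L)$ uniformly in $s$. Indeed, $G$ grows exponentially on the half-line, so $\int|s^2G|(L^2+|s^2G|)^{-3/2}|dy|=O(1/L)$. Thus $\Psi_\infty$ gives $|\Phi(-y_*)/\Phi(y_*)|\ge e^{Ly_0/p}$. For $\Psi_H$, however, $\Phi$ is $y^{1/2-2s/p}$ times an even function, so this ratio is at most $e^{2\pi|s|/p}$. For small $\delta$ the two solutions cannot be proportional.

\bigskip
\centerline{\it (ii) Frequencies comparable with $l$}
\medskip

From here on $p=1$ or $2$. We first continue $A$ to the whole quadrant. Differentiating (\ref{action}) in $L$ at fixed $\omega$ gives $A-wA'=\oint dv/\sqrt{v^2-v^{p+2}-w^2}$, where $v=1/r$. For large real $w$ the two turning points are complex conjugates. They merge at the photon sphere when $w$ decreases to $w_0$, where $w_0=2/\sqrt{27}$ for $D=4$ and $w_0=1/2$ for $D=5$. The integral is therefore the complete elliptic integral regular at $w_0$, whose classical form is
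\begin{equation}
A-wA'=2\pi K(w),\qquad
K(w)=\frac1{\sqrt p}\;{}_2F_1\!\left(\frac\alpha2,1-\frac\alpha2;1;1-\frac{w^2}{w_0^2}\right).
\end{equation}
The sign is fixed by (\ref{largeE}). So is the integration constant, and we find $A(w)=2\pi\int_1^\infty K(wv)\,v^{-2}dv$. At $w_0$ the contour in (\ref{action}) closes into a loop around the horizon. Its residue, with $A(w_0)>0$, gives $A(w_0)=w_0/T$. Hence
\begin{equation}
\nu(w)\equiv\frac i{2\pi}\left[\frac wT-A(w)\right]=iw\int_{w_0}^wK(v)\,\frac{dv}{v^2}.
\label{nu}
\end{equation}

Euler's integral writes $K$ as a positive superposition of the functions $(1-t+tw^2/w_0^2)^{-\alpha/2}$, $0<t<1$. Their arguments lie in $[0,\pi\alpha/2]$. So ${\rm Re}\,K>0$ and ${\rm Re}\,A>0$ throughout the quadrant. Along each ray, ${\rm Im}\,\nu/|w|$ has derivative ${\rm Re}\,K/|w|^2$, and it increases from $-\infty$ to $\cos(\arg w)/2\pi T$. The curve $\Lambda=\{{\rm Im}\,\nu=0\}$ therefore meets each ray $-\pi/2<\arg w\le0$ exactly once, and misses the imaginary axis. On $\Lambda$ we have ${\rm Im}(w\nu')={\rm Re}\,K\ne0$, so $\nu$ increases along it from $0$ to $\infty$. We call the inverse function $w(\nu)$.

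We now show that
\begin{equation}
X=e^{LA(w)}\left[1+O(1/L)\right]
\label{global}
\end{equation}
uniformly near every $w\ne0$ with $0\le\varphi<\pi/2$. Write $y=y_1+iy_2$. In $\Sigma$, the derivative
\[
(\ln G)'=(1+2/p)\tanh(y/2)-\coth(y/2)
\]
has positive imaginary part, and its real part has the sign of $\cosh y_1-(p+1)\cos y_2$. Thus $\arg G$ increases along horizontal lines, from $-\pi$ to $2y_2/p$. It equals $0$ on the bottom edge and $2\pi/p$ on the top edge. Where ${\rm Re}(\ln G)'\le0$, integrating upwards from the bottom edge gives $\arg G<0$. So for $0<\vartheta<\pi$, the level curve $\arg G=\vartheta$ runs from $i\pi$ to $\infty+ip\vartheta/2$, with tangent $1/(\ln G)'$ in the fourth quadrant.

Of the four Wronskians in (\ref{X}), $\langle1,2\rangle=2s$ is known. For the others we give progressive paths, using the principal root of $\hat Q$.
\begin{itemize}
\item For $\langle-1,0\rangle=-\xi\langle0,1\rangle$, take the positive real axis, where $0\le\arg\hat Q\le2\varphi<\pi$.

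\item For $\langle-1,1\rangle$, choose $0<\vartheta_1<\pi-2\varphi$ and $2\varphi<\vartheta_2<\pi$. Come in along the mirror image of the level curve $\vartheta_2$, where ${\rm Im}\,\hat Q<0$ and $dy$ is in the first quadrant. Cross horizontally just below $i\pi$, where $\hat Q\simeq1$. Leave along the level curve $\vartheta_1$, where ${\rm Im}\,\hat Q>0$ and $dy$ is in the fourth quadrant. At both ends ${\rm Re}(sr)\to+\infty$, so the recessive solutions are $\Psi_{-1}$ and $\Psi_1$.

\item For $\langle0,2\rangle$, take $0<a'\ll a\ll1$. Go straight from $0$ to $a'+i(\pi-a/2)$. There $-\pi<\arg G<-2\varphi$, so ${\rm Im}\,\hat Q<0$, and $dy$ is in the first quadrant. Go straight on to $a+i(\pi+a')$, with $\hat Q\simeq1$. Then go horizontally to $+\infty$. On this last piece $\arg(s^2G)$ slightly exceeds $2\varphi+2\pi/p$. As $p\le2$, it lies strictly between $\pi$ and $3\pi$, and $\hat Q$ avoids the negative axis. The recessive solutions at the ends are $\Psi_0$ and $\Psi_2$.
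\end{itemize}
On each path ${\cal V}=O(1/L)$. The integral converges at $y=0$ because the term $-1/4y^2$ in $U$ cancels the singular part of $Q^{-1/4}(Q^{-1/4})''$.

These paths remain progressive when $w$ varies in a small disc. On that disc, $X=B_0e^{LB_1}[1+O(1/L)]$, where $B_0\ne0$ and $B_1$ are holomorphic and independent of $l$. Suppose that (\ref{global}) holds on an open part of the disc. Taking logarithmic derivatives shows that $B_0$ and $B_1-A$ are constant, so (\ref{global}) holds on the whole disc. By (\ref{largeE}) it holds for large $|w|$ and small $\varphi$. A finite chain of discs completes the proof.

Since ${\rm Re}\,A>0$, Eq.~(\ref{exact}) becomes $e^{-2\pi iL\nu(w)}=-1+O(1/L)$. By Rouch\'e's theorem, {\it for large $l$ the QN frequencies with $\omega/L$ in a compact subset of $\{w\ne0,\ -\pi/2\le\arg w<0\}$ are simple, and are exactly those given by (\ref{BS})}, with $w(\nu)$ defined by (\ref{nu}).

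\bigskip
\centerline{\it (iii) Counting the modes}
\medskip

Let the number of harmonics with given $l$ be asymptotic to $m_0L^p$. For $D=4$, $m_0=2$. For $D=5$, $m_0=1$ for scalar harmonics, and $m_0=2$ for vector and tensor ones. Let $N(\Omega)$ count the QN frequencies of one perturbation type with $1\le|\omega|\le\Omega$, on both sides of the imaginary axis and with multiplicity. {\it For $D=4,5$,}
\begin{equation}
N(\Omega)=\frac{2m_0}{D-1}\,\Omega^{D-1}\int_0^\infty\frac{d\nu}{|w(\nu)|^{D-1}}+o(\Omega^{D-1}).
\label{weyl}
\end{equation}
The integral converges because $|w(\nu)|\sim2\pi T\nu$.

We first bound the number of modes near the real axis, which part (ii) left out. The function $P=F(s)F(-s)$ is holomorphic for $|\arg w|<\pi/4$, is real for real $w$, and vanishes at every QN frequency there. By (\ref{crude}), the subharmonic functions $L^{-1}\ln|P|$ are locally uniformly bounded above. By (\ref{grey}), (\ref{global}) and reflection, they converge almost everywhere to $\max(0,-2\pi\,{\rm Im}\,\nu)$.

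Subharmonic functions with these two properties converge in $L^1_{\rm loc}$ (\cite{hormander}, Theorem 4.1.9). Taking Laplacians, the counting measure of the zeros of $P$, divided by $L$, tends to $|d\nu|$ on $\Lambda\cup\bar\Lambda$. This measure gives no weight to the real axis. Let $n_l(\Omega)$ be the number of modes of given $l$ in the quadrant with $1\le|\omega|\le\Omega$. With (i) and (ii), we conclude that for each $\sigma>0$,
\begin{equation}
\frac{n_l(\Omega)}\Omega\to\sigma\,\big|\{\nu\ge0:\ |w(\nu)|\le1/\sigma\}\big|
\qquad(\Omega\to\infty,\ L/\Omega\to\sigma).
\label{limit}
\end{equation}

To sum over $l$ we need a uniform bound. By (i), $n_l(\Omega)=0$ for $L>\Omega/\delta$. For the other $l$, the modes with bounded $|\omega|/L$ number $O(L)$, by (\ref{limit}). The rest have $\varphi<\delta$. Those with $|E|\ge E_0$ number $O(\Omega)$, by (\ref{largemodes}). For $|E|\le E_0$ the function $X$ is bounded, so the roots of (\ref{exact}) lie in a vertical strip of fixed width. Jensen's formula, on discs of fixed radius centered where $|e^{\omega/T}|>|X|+2$, bounds their number per unit length.

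Hence $n_l(\Omega)=O(\Omega)$ uniformly in $l$. Dominated convergence gives
\[
\frac{N(\Omega)}{\Omega^{p+2}}\to2m_0\int_0^\infty\sigma^{p+1}\big|\{\nu\ge0:\ |w(\nu)|\le1/\sigma\}\big|\,d\sigma ,
\]
and exchanging the two integrals gives (\ref{weyl}).

As a check, take $D=4$ and the sector $-\vartheta\le\arg\omega\le0$, with $\vartheta$ small. Since $w\simeq w_0(1-i\nu)$, its share of the constant in (\ref{weyl}) is $2\vartheta/3w_0^3+O(\vartheta^2)$. For a black hole of mass $M=1/2$ the leading term equals $54\sqrt3\,M^3\vartheta$, which is Stucker's value \cite{stucker}.

\section{Discussion of results and future directions}

The limit $T\ln3$ and the correction found in \cite{CLY} are the first two terms of the expansion (\ref{allorders}). They describe the modes with $l^2\ll n^{(D-3)/(D-2)}$, which in four and five dimensions are a vanishing fraction of the spectrum. As $l$ grows, the real part passes through the crossover (\ref{cross}) and then increases as a power of $l$. In four and five dimensions, a single curve $\Lambda$ joins these modes to those of the photon sphere, and it determines the Weyl constant. The five-dimensional electromagnetic field obeys the same Weyl law, although each of its multipoles has a bounded spectrum.

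Several problems are left. Like \cite{CLY}, we have not treated gravitational scalar perturbations for $D>4$, whose potential is not of the form (\ref{wave}). Near the real axis we have only counted the modes; for the four-dimensional scalar field their positions are given in \cite{HZ}. The Weyl law for $D\ge6$ remains open. Equation (\ref{exact}), the results for large $|\omega|/L$ and the exclusion of low frequencies hold there, but the paths of part (ii) require $D\le5$. Finally, we have not examined whether the series (\ref{allorders}) is Borel summable, or how the argument extends to charged and rotating black holes.

\end{document}
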